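\documentclass[a4paper,twoside]{article}

\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{}{\textbf.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Der}{D}
\DeclareMathOperator{\ap}{ap}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\trace}{trace}
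\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\without}{\sim}
\DeclareMathOperator{\restrict}{\llcorner}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbf R}
\newcommand{\G}{\mathbf G(n,m)}
\newcommand{\B}{\mathbf B}
\newcommand{\U}{\mathbf U}
\newcommand{\LL}{\mathscr L}
\newcommand{\HH}{\mathscr H}
\newcommand{\DD}{\mathscr D}
\newcommand{\PP}{\mathscr P}

\title{Rectifiability of class $\infty$ for stationary varifolds of
anisotropic integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the support of an integral varifold which is stationary for a
smooth anisotropic integrand is covered, up to a null set, by countably many
smooth submanifolds. Dimension, codimension, and multiplicity are arbitrary.
The integrand is subject to the quadratic exposed condition, which in
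codimension one holds for every uniformly convex norm. At almost all points,
the varifold in fact agrees to infinite order with a smooth one. Real
densities bounded from below, dependence on the position, and smooth
prescribed mean curvature are allowed. The method also yields the
perpendicularity of anisotropic mean curvature at points of higher
multiplicity. It rests on an excess decay estimate and on applying the pointwise differentiability theory of
distributions to projections of the varifold.
\end{abstract}

\paragraph{MSC-classes 2020} 49Q15 (Primary); 49Q20, 46F10, 35J47 (Secondary).

\section{Introduction}

Allard's theorem in~\cite{All72} describes a stationary integral varifold near
its points of density one. For the area integrand, much is also known at
points of higher density. Brakke proved in~\cite[5.8]{Bra78} that the mean
curvature of an integral varifold of locally bounded first variation is
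perpendicular. Rectifiability of class~$2$ is due to Schätzle~\cite{Sch04} and
Menne~\cite{Men13}; Santilli~\cite{San21} treated real densities when the mean
curvature is bounded. For stationary integral varifolds, Brena, De Lellis, and
Franceschini established rectifiability of class~$\infty$ in~\cite{BDF25}, and
the recent preprint~\cite{OAI26} obtains regularity almost everywhere.

This theory relies on the monotonicity formula, which is peculiar to the area
integrand and its linear images (see~\cite{All74}). Its extension to elliptic
integrands is singled out as an open problem by Kolasiński and Santilli in the
introduction of~\cite{KS25}. Here, we obtain the anisotropic counterpart of
the rectifiability theorem of~\cite{BDF25} and, with the same tools, that of
Brakke's theorem.

\emph{Throughout this introduction, we suppose $1 \leq m < n$ are integers,
$\Omega$ is an open subset of $\R^n$, the integrand $F : \Omega \times \G \to
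(0,\infty)$ is of class~$3$ and satisfies the quadratic exposed condition, and
$V$ is an $m$ dimensional rectifiable varifold in~$\Omega$ whose density
$\Theta$ is at least $1$ at $\|V\|$ almost all points.} In particular, $V$ may
be any integral varifold.

The quadratic exposed condition (see~\ref{def:qec}) is the hypothesis under
which De Rosa, Firester, and Tsiamis extended Allard's theorem to arbitrary
codimension in~\cite{DFT26}. It holds for all integrands of codimension one
associated with uniformly convex norms and, in every codimension, for all
integrands close to area together with their derivatives up to order two
(see~\ref{example:qec}).

\subsection{Rectifiability and perpendicularity}

The first variation of $V$ with respect to $F$ is denoted by $\delta_F V$. The
stationary case of the following theorem is $h = 0$.

\begin{citing}[\textbf{Theorem A} \textrm{(see \ref{corollary:support})}]
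Suppose $F$ and $h : \Omega \times \G \to \R^n$ are of class~$\infty$ and
\begin{equation*}
	(\delta_F V)(X) = - {\textstyle\int} h(z,S) \bullet X(z) \ud V(z,S)
	\quad \text{for $X \in \DD(\Omega,\R^n)$}.
\end{equation*}

Then, countably many $m$ dimensional submanifolds of class~$\infty$ cover
$\HH^m$ almost all of $\spt \|V\|$.
\end{citing}

To our knowledge, the best previous results for anisotropic integrands are the
following two. In codimension one, the support is rectifiable of class~$2$ if
it has locally finite $\HH^m$ measure and the anisotropic mean curvature is
bounded (see~\cite{KS25}). In every codimension, integral varifolds are regular
near flat points of density one (see~\cite{All86} and~\cite{DFT26}). At points
of higher multiplicity, Theorem~A thus improves class~$2$ to class~$\infty$
for hypersurfaces and class~$1$ to class~$\infty$ in higher codimension. Since
$F$ may depend on the position, the theorem also applies in manifolds
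(see~\ref{remark:invariance}).

The submanifolds approximate the whole varifold, including the sheets which
they do not contain and the density.

\begin{citing}[\textbf{Theorem B} \textrm{(see \ref{thm:smooth})}]
Suppose $F$, $h$, and $V$ are as in Theorem~A.

Then, there exists a countable family of pairs $(M,\vartheta)$, each
consisting of an $m$ dimensional submanifold $M$ and a positive function
$\vartheta$ on~$M$, both of class~$\infty$, with the following property. For
$\|V\|$ almost all $b$, some pair satisfies $b \in M$ and, as $r \to 0+$,
\begin{gather*}
	\sup \{ \dist(z,M) : z \in \B(b,r) \cap \spt\|V\| \} = O(r^l), \\
	{\textstyle\int} \psi \big( \tfrac{z-b}r, S \big) \ud V(z,S) -
	{\textstyle\int_M} \psi \big( \tfrac{z-b}r, \Tan(M,z) \big)
	\vartheta(z) \ud \HH^m z = O(r^l)
\end{gather*}
for every positive integer $l$ and every $\psi \in \DD(\R^n \times \G,\R)$.
\end{citing}

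Our last theorem only requires the first variation to be a measure. We write
$\mathbf h_F(V,\cdot)$ for the density of the absolutely continuous part of
$-\delta_F V$ with respect to~$\|V\|$.

\begin{citing}[\textbf{Theorem C} \textrm{(see \ref{thm:perp})}]
Suppose $F$ does not depend on the position and $\|\delta_F V\|$ is a Radon
measure.

Then, at $\|V\|$ almost all $b$, the function $\Theta$ is $(\|V\|,m)$
approximately differentiable and, with $T = \Tan^m(\|V\|,b)$,
\begin{equation*}
	\Theta(b) \, \mathbf h_F(V,b) \bullet v = F(T) \ap \Der \Theta(b)(v)
	\quad \text{for $v \in T$}.
\end{equation*}
If $V$ is integral, then $\mathbf h_F(V,b)$ is perpendicular to $T$ for $\|V\|$
almost all~$b$.
\end{citing}

Kolasiński and Santilli proved perpendicularity in~\cite{KS26} at points of
density one, for hypersurfaces of bounded anisotropic mean curvature. At the
end of their introduction, they pose the case of higher density as an open
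problem. Theorem~C solves it.

\subsection{Concept of the proofs}

For the area integrand, points of higher multiplicity are studied through
multiple valued Lipschitzian approximations. As explained in~\cite{KS26}, the
anisotropic approximation available gives too little control for that purpose.
Our point of view instead resembles that of Menne's theory of pointwise
differentiability of distributions in~\cite{Men21}: the rough object is not
represented by a function at all, but is treated as a functional and measured
in norms of negative order. Our functionals are the projections of $V$ onto a
plane, weighted by functions of the height or of the tangent plane. The first
variation controls their partial derivatives in exactly such norms. This is
used three times.

Firstly, weighting by bounded functions of the normalised height gives
compactness of the normalised heights in measure. A Sobolev inequality
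excludes concentration. At almost every point, the excess with respect to
curved approximate solutions therefore decays at any prescribed rate
(see~\ref{thm:decay} and~\ref{thm:polynomial}). The plan of comparing with
curved solutions at points where the sheets have mostly collapsed is that
of~\cite{BDF25}.

Secondly, the projected weight satisfies a first order system up to errors
which are small in a negative norm. By the theorem that~\cite{Men21} derives
from its Poincaré inequality in negative norms, this distribution is pointwise
differentiable of every order, and then so is its first moment. The Lusin type
theorem of~\cite{Men21} turns these two distributions into the submanifolds and
densities of Theorem~B.

Thirdly, the same two theorems, applied to the multiplicity function of the
projection, prove Theorem~C.

Apart from these and from classical results, we use one recent theorem: the
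Michael--Simon type inequality in the preprint~\cite{DGPR26} of De Philippis,
Gennaioli, Pigati, and Rindler, which is stated in~\ref{miniremark:dgpr}.

\subsection{Remaining questions}

We make no assertion on regularity in a neighbourhood of almost every point,
nor do we claim that the covering submanifolds solve the Euler--Lagrange system
exactly. In higher codimension, we do not know whether the quadratic exposed
condition may be replaced by the atomic condition of~\cite{DDG18} together with
the Legendre--Hadamard condition.

\subsection{Notation}

We follow \cite{Fed69} and~\cite{All72}. Thus, $\B(a,r)$ and $\U(a,r)$ are
closed and open balls, and members of $\G$ are identified with orthogonal
projections. Finite dimensional spaces carry Euclidean norms, and composition
of linear maps is written as juxtaposition. We let $k = n-m$, write points of
$\R^n = \R^m \times \R^k$ as $z = (x,y)$, and put $\pi(z) = x$. Functions of $x$
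or of $y$ are also regarded as functions of~$z$. We abbreviate $\int_{A \times
\G} \cdots \ud V$ by $\int_A \cdots \ud V$. The symbol $\lesssim$ denotes an
inequality up to a constant factor independent of the radius, the test
function, and the index of the sequence under consideration.

\section{Basic properties}

In this section, we fix the hypotheses
in~\ref{miniremark:stress}--\ref{miniremark:generic} and derive a Sobolev
inequality in~\ref{miniremark:dgpr}--\ref{corollary:lower}. The facts on
distributions that we need are collected
in~\ref{miniremark:distributions} and~\ref{lemma:compactness}.

\begin{miniremark} \label{miniremark:stress}
Suppose $F : \Omega \times \G \to (0,\infty)$ is of class~$3$. We define
$B(z,S) \in \Hom(\R^n,\R^n)$ by requiring
\begin{equation*}
	\trace ( \Lambda B(z,S) ) = \tfrac{\mathrm d}{\mathrm dt} \big|_{t=0}
	F \big( z, (1+t\Lambda)[S] \big) \, \big\| {\textstyle\bigwedge_m}
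	\big( (1+t\Lambda)|S \big) \big\|
\end{equation*}
for $\Lambda \in \Hom(\R^n,\R^n)$. The function $B$ is of class~$2$, and of
class~$\infty$ if $F$ is; it is the transpose of the tensor used
in~\cite{DDG18}. The right hand side depends only on $\Lambda|S$ and equals
$F(z,S) \trace(\Lambda|S)$ if $\Lambda[S] \subset S$. Hence,
\begin{equation*}
	\im B(z,S) = S, \qquad B(z,S) v = F(z,S) v \quad \text{for $v \in S$}.
\end{equation*}
The first variation of a varifold $V$ is given by
\begin{equation*}
	(\delta_F V)(X) = {\textstyle\int} \trace ( \Der X(z) B(z,S) ) +
	\grad_z F(z,S) \bullet X(z) \ud V(z,S).
\end{equation*}
\end{miniremark}

\begin{definition} \label{def:qec}
We say that $F$ satisfies the \emph{quadratic exposed condition} if and only
if, for $z \in \Omega$ and $T \in \G$, there exists $\Lambda \in
\Hom(\R^n,\R^n)$ with
\begin{equation*}
	\Lambda | T = 0, \qquad \trace ( \Lambda B(z,S) ) \geq |S-T|^2 \quad
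	\text{for $S \in \G$}.
\end{equation*}
\end{definition}

\begin{example} \label{example:qec}
The condition was introduced by Jakimiuk, Kolasiński, and Leśniak, see
\cite[\S\,2]{DFT26}; we do not require uniformity in $z$ or~$T$. It follows
from the uniform scalar atomic condition of De Rosa and Tione~\cite{DT22},
which holds near the area integrand. Next, suppose $k = 1$ and $F(z,S) =
\phi(\nu)$, where $\nu$ is a unit normal of $S$ and $\phi$ is a uniformly convex
norm that may depend on~$z$. Then, $B(z,S)u = \phi(\nu) u - (u \bullet \nu) \grad
\phi(\nu)$. If $\mu$ is a unit normal of~$T$ and $\Lambda u = (u \bullet \mu)
\grad \phi(\mu)$, then, as in~\cite[3.2]{All86},
\begin{align*}
	\trace ( \Lambda B(z,S) ) & = \phi(\mu)\phi(\nu) - ( \mu \bullet \grad
	\phi(\nu) ) ( \nu \bullet \grad \phi(\mu) ) \\
	& \geq \phi(\mu) \big( \phi(\nu) - | \nu \bullet \grad \phi(\mu) |
	\big) \gtrsim |S-T|^2.
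\end{align*}
\end{example}

\begin{remark} \label{remark:invariance}
Pulling back $F$ by a diffeomorphism changes $B$ by a conjugation and a
positive factor, hence preserves the condition. Therefore, Theorems A and~B
transfer to manifolds by means of charts.
\end{remark}

\begin{miniremark} \label{miniremark:setup}
\emph{For the remainder of the paper, we suppose that $F$ is of class~$3$ and
satisfies the quadratic exposed condition, that $H : \Omega \times \G \to \R^n$
is of class~$1$, that $V$ is an $m$ dimensional rectifiable varifold in~$\Omega$
with $\Theta = \boldsymbol\Theta^m(\|V\|,\cdot) \geq 1$ at $\|V\|$ almost all
points, and that the distribution $\sigma$, defined by
\begin{equation*}
	\sigma(X) = {\textstyle\int} \trace ( \Der X(z) B(z,S) ) + H(z,S)
	\bullet X(z) \ud V(z,S),
\end{equation*}
is representable by integration.} The formula then holds for all $X$ of
class~$1$ with compact support. In Theorems A and~B, we have $H = h + \grad_z F$
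and $\sigma = 0$. In Theorem~C, we have $H = 0$ and $\sigma = \delta_F V$.
\end{miniremark}

\begin{miniremark} \label{miniremark:generic}
Suppose $M$ is an $m$ dimensional submanifold of class~$1$. We term $b \in M$
\emph{generic} (with respect to~$M$) if and only if $1 \leq \Theta(b) < \infty$,
\begin{equation*}
	\|V\| ( \B(b,r) \without M ) + {\textstyle\int_{M \cap \B(b,r)}} |
	\Theta - \Theta(b) | \ud \HH^m = o(r^m),
\end{equation*}
and, for some vector $\mathbf h(b)$, the total variation on $\B(b,r)$ of the
measure $\sigma + \mathbf h(b) \|V\|$ is $o(r^m)$. By \cite[2.9.9, 2.9.10,
2.10.19, 3.2.29]{Fed69}, $\|V\|$ almost all points of $M$ are generic, and
countably many such $M$ cover $\|V\|$ almost all of~$\Omega$. Moreover, $\mathbf
h$ is the density of the absolutely continuous part of~$-\sigma$. At a generic
point~$b$, with $T = \Tan(M,b)$, there holds
\begin{equation} \label{eq:sigma}
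	\|\sigma\| \, \B(b,r) = O(r^m), \qquad {\textstyle\int_{\B(b,r)}}
	\dist(z-b,T) \ud \|\sigma\| z = o(r^{m+1}).
\end{equation}
\end{miniremark}

\begin{miniremark} \label{miniremark:dgpr}
The following is \cite[Theorem 1.1]{DGPR26}, for square matrices. \emph{If
$\mathscr K$ is a compact convex set of $n \times n$ matrices of rank at
least~$m$, then there exists $\Gamma < \infty$ with the following property.
Whenever $A$ is a Borel subset of $\R^n$ with $\HH^m(A) < \infty$, $\mu$ is a
finite measure absolutely continuous with respect to $\HH^m \restrict A$, $\Xi :
A \to \mathscr K$ is a Borel function, and the row-wise divergence of $\Xi\mu$
is a finite measure, there holds}
\begin{equation*}
	\mu(\R^n) \leq \Gamma \HH^m(A)^{1/m} \, \| \Div (\Xi\mu) \| (\R^n).
\end{equation*}
Earlier results in this direction include~\cite{FT26}.
\end{miniremark}

\begin{lemma} \label{lemma:sobolev}
Every point of $\Omega$ has a neighbourhood such that all nonnegative functions
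$\psi$ of class~$1$ with compact support therein satisfy
\begin{equation*}
	{\textstyle\int} \psi \ud \|V\| \lesssim \|V\| ( \{ \psi > 0 \} )^{1/m}
	\big( {\textstyle\int} \psi \ud \|\sigma\| + {\textstyle\int} \psi |H|
	+ | \Der \psi \, B | \ud V \big).
\end{equation*}
\end{lemma}

\begin{proof}
Suppose $b \in \Omega$, $\nu$ is a probability measure over $\G$, and the image
of $\Xi = \int B(b,S) \ud \nu \, S$ is contained in some $T \in \G$. With
$\Lambda$ as in~\ref{def:qec}, we have $\Lambda \Xi = 0$, hence $\nu$ is
concentrated at $T$ and $\Xi = B(b,T)$. Thus, all convex combinations of the
maps $B(b,S)$ have rank at least~$m$. By compactness, the same holds for the
convex hull of $B [ \B(b,\epsilon) \times \G ]$ if $\epsilon$ is small. We
apply~\ref{miniremark:dgpr} to the transposes, with $\mu = \psi \|V\|$ and $A =
\{ \psi > 0, \Theta \geq 1 \}$. It remains to note $\HH^m(A) \leq \|V\| ( \{ \psi
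> 0 \} )$ and
\begin{equation*}
	{\textstyle\int} \psi \trace ( \Der X \, B ) \ud V = \sigma(\psi X) -
	{\textstyle\int} \psi H \bullet X + \Der \psi ( BX ) \ud V. \qedhere
\end{equation*}
\end{proof}

\begin{corollary} \label{corollary:lower}
If $\sigma = 0$, then $\|V\| \, \B(z,r) \gtrsim r^m$ for $z \in \spt\|V\|$ and
small $r$, locally uniformly in~$z$.
\end{corollary}

\begin{proof}
Let $\mu(s) = \|V\| \, \B(z,s) > 0$. Approximating characteristic functions of
balls by~$\psi$, we obtain $\mu(s) \leq \Gamma \mu(s)^{1/m} ( \mu(s) + \mu'(s) )$
for almost all small~$s$. Hence, either $\mu(r) \geq (2\Gamma)^{-m}$, or
$(\mu^{1/m})'(s) \geq (2m\Gamma)^{-1}$ for almost all $0<s<r$.
\end{proof}

\begin{miniremark} \label{miniremark:distributions}
Suppose $R$ is a distribution in $\R^m$ with values in a Euclidean space;
measures and locally summable functions are regarded as distributions. We let
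\begin{equation*}
	|R|_{i,a,r} = \sup \big\{ r^{-m} R(\phi) : \spt \phi \subset \B(a,r), \
	\sup \| \Der^i \phi \| \leq r^{-i} \big\}.
\end{equation*}
Then, $R$ is \emph{pointwise differentiable of order~$l$ at~$a$} if and only if
$|R-P|_{i,a,r} = o(r^l)$ for some $i$ and some polynomial function $P$ of degree
at most~$l$. In this case, $P$ is unique and $\pt \Der^l R(a) = \Der^l P(a)$.
Equivalently, one may require $(R-P) ( \phi((\cdot-a)/r) ) = o(r^{m+l})$ for
each fixed test function~$\phi$, see \cite[\S\S\,1.1, 1.2]{Men21}. The first
form shows that the property is preserved under multiplication by functions of
class~$\infty$. We use two theorems from~\cite{Men21}.
\begin{enumerate}
	\item \label{item:derivatives} (\cite[Theorem E]{Men21}) \emph{If
	$\Der_1 R, \ldots, \Der_m R$ are pointwise differentiable of order
	$l \geq 0$ at~$a$, then $R$ is pointwise differentiable of order $l+1$
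	at~$a$.} Moreover, $\pt \Der^1 R(a)(v) = \pt \Der^0 ( \Der_v R )(a)$.
	\item \label{item:lusin} (\cite[Theorem D]{Men21}) \emph{If $R$ is
	pointwise differentiable of order~$l$ at each point of~$K$ and $\epsilon
	> 0$, then there exists a function $g$ of class~$l$ such that $\Der^i
	g(a) = \pt \Der^i R(a)$ for $i = 0, \ldots, l$ and all $a \in K$ outside a
	set of $\LL^m$ measure less than~$\epsilon$.}
\end{enumerate}
\end{miniremark}

\begin{lemma} \label{lemma:compactness}
Suppose $\rho_j$, $\alpha_j$, and $\epsilon_j$ are real, vector, and matrix
valued measures and $u_j$ are summable functions, all supported in a fixed ball
of~$\R^m$,
\begin{equation*}
	\Der \rho_j = \alpha_j + \Div \epsilon_j,
\end{equation*}
the total variations of $\alpha_j$ are bounded, and those of $\epsilon_j$ and of
$\rho_j - u_j \LL^m$ tend to~$0$.

Then, a subsequence of $u_j$ converges in measure.
\end{lemma}

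\begin{proof}
Mollifying at sufficiently small scales, we may assume that $\rho_j$,
$\alpha_j$, and $\epsilon_j$ are smooth and that $\rho_j - u_j \to 0$ in $\mathbf
L_1$. If $\Psi$ is the fundamental solution of the Laplacian, then
\begin{equation*}
	\rho_j = {\textstyle\sum_i} \Der_i \Psi \ast (\alpha_j)_i +
	{\textstyle\sum_{i,l}} \Der_i \Der_l \Psi \ast (\epsilon_j)_{il}.
\end{equation*}
As $\Der \Psi$ is locally summable, the first sums form a relatively compact
sequence in $\mathbf L_1^{\mathrm{loc}}$. The second sums tend to $0$ in measure
by the weak type $(1,1)$ estimate for singular integrals, see \cite[Chapter
II]{Ste70}.
\end{proof}

\begin{remark}
This is a variant of Allard's strong constancy lemma \cite[\S\,1]{All86}; the
proof is that of De Philippis, De Rosa, and Ghiraldin in~\cite{DDG18}.
\end{remark}

\section{Decay of the excess}

Here, we linearise the first variation along a curved graph
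in~\ref{miniremark:graphs}--\ref{miniremark:operator} and prove the basic decay
estimate in~\ref{thm:decay}.

\begin{miniremark} \label{miniremark:graphs}
For $p \in \Hom(\R^m,\R^k)$, we define
\begin{gather*}
	I(p) v = (v,pv), \quad T(p) = \im I(p), \quad N(p)(x,y) = y - px, \\
	\beta(z,p) = \pi B(z,T(p)).
\end{gather*}
Given $z \in \Omega$, $|p| \leq 1$, and $S \in \G$, we abbreviate
\begin{equation*}
	\tau = |S - T(p)|, \qquad q = F(z,T(p))^{-1} N(p) B(z,S) I(p) \in
	\Hom(\R^m,\R^k).
\end{equation*}
We have $B(z,T(p')) = I(p') \beta(z,p')$, $N(p) I(p') = p'-p$, and $\beta(z,p) I(p)
= F(z,T(p)) 1$. Therefore, locally uniformly in~$z$,
\begin{equation} \label{eq:q}
	|N(p) B(z,S)| \lesssim \tau, \qquad q = p'-p + O(\tau^2) \quad \text{if
	$S = T(p')$ and $|p'| \leq 2$}.
\end{equation}
For all other planes $S$, we have $\tau \gtrsim 1$. Finally, we let $Z(r) = \{
(x,y) : |x| \leq r, |y| \leq r \}$.
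\end{miniremark}

\begin{lemma} \label{lemma:algebra}
Suppose $0 \in \Omega$.

Then, there exist $0 < \delta_0 \leq 1$ and a function $J$, as smooth as~$B$,
with values $J(z,p) \in \Hom(\R^k,\R^n)$, such that the following four
statements hold uniformly for $z \in Z(\delta_0)$, $|p| \leq \delta_0$, and $S
\in \G$; here, $A(z,p)(q') = \Der_p \beta(z,p)(q') J(z,p)$ for $q' \in
\Hom(\R^m,\R^k)$.
\begin{enumerate}
	\item \label{item:kernel} $B(z,T(p)) J(z,p) = 0$, hence $|B(z,S) J(z,p)|
	\lesssim \tau$.
	\item \label{item:linear} $\pi B(z,S) J(z,p) = A(z,p)(q) + O(\tau^2)$.
	\item \label{item:elliptic} $\trace ( q' A(z,p)(q') ) \gtrsim |q'|^2$.
	\item \label{item:coercive} $\trace ( N(p) B(z,S) J(z,p) ) \gtrsim
	\tau^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\Lambda$ as in~\ref{def:qec} for the point $0$ and the plane $T(0)$,
and write $\Lambda = J_0 N(0)$ with $J_0 \in \Hom(\R^k,\R^n)$. The function
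$\trace ( p' \beta(0,p') J_0 ) = \trace ( \Lambda B(0,T(p')) )$ of~$p'$ has a
minimum at $0$, hence $\beta(0,0) J_0 = 0$. Therefore,
\begin{equation*}
	J(z,p) = \big( 1 - F(z,T(p))^{-1} B(z,T(p)) \big) J_0
\end{equation*}
satisfies $J(0,0) = J_0$, and (\ref{item:kernel}) holds because $B^2 = FB$.
Taylor's formula for $\beta(z,\cdot)$ and~\eqref{eq:q} yield
(\ref{item:linear}). For $S = T(p')$ with $|p'| \leq 2$, they also yield
\begin{equation*}
	\trace ( N(p) B(z,S) J(z,p) ) = \trace \big( (p'-p) A(z,p)(p'-p) \big) +
	O(|p'-p|^3).
\end{equation*}
Statement (\ref{item:coercive}) holds for $(z,p) = (0,0)$ by the choice
of~$\Lambda$. The expansion thus implies (\ref{item:elliptic}) for $(z,p) =
(0,0)$, hence for small $(z,p)$. It then implies (\ref{item:coercive}) for small
$(z,p)$ and all $S$ in a fixed neighbourhood of~$T(0)$. Outside that
neighbourhood, (\ref{item:coercive}) persists for small $(z,p)$ by uniform
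continuity.
\end{proof}

\begin{miniremark} \label{miniremark:operator}
In the situation of~\ref{lemma:algebra}, we define operators $L_{z,p}$ with
constant coefficients, acting on $\R^k$ valued functions $u$ on~$\R^m$, by
\begin{equation*}
	(L_{z,p} u) \bullet \upsilon = \Div \big( A(z,p)(\Der u) \upsilon \big)
	\quad \text{for $\upsilon \in \R^k$},
\end{equation*}
and we let $L = L_{0,0}$. Taking $q'$ of rank one
in~\ref{lemma:algebra}\,(\ref{item:elliptic}) shows that $L$ is elliptic.

Suppose $0 < r \leq \delta_0$ and $g : \B(0,r) \to \R^k$ is of class~$2$. We let
$w(z) = y - g(x)$,
\begin{equation*}
	\|g\|_r = \sup_{\B(0,r)} \big( r^{-1}|g| + |\Der g| + r |\Der^2 g| \big),
	\quad \exc(g,r) = \big( r^{-m-2} {\textstyle\int_{Z(r)}} |w|^2 \ud \|V\|
	\big)^{1/2}.
\end{equation*}
Assume $\|g\|_r \leq \delta_0$. We evaluate $\tau$ and $q$ with $p = \Der g(x)$,
so that $\Der w = N(p)$, and put $J_g(z) = J(z,\Der g(x))$. We define $E_g(x) \in
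\R^k$ by requiring that, for $\upsilon \in \R^k$,
\begin{equation*}
	E_g(x) \bullet \upsilon = \trace \big( \Der (J_g \upsilon)(z) B(z,S) \big)
	+ H(z,S) \bullet J_g(z) \upsilon
\end{equation*}
at $z = (x,g(x))$ and $S = T(\Der g(x))$. Replacing this pair by an arbitrary
pair $((x,y),S)$ changes the right hand side by $O \big( (1+|\Der^2
g|)(|w|+\tau)|\upsilon| \big)$. Hence, for $\R^k$ valued functions $\psi$ of
class~$1$ supported in the interior of $Z(r)$,
\begin{equation} \label{eq:main}
	\sigma(J_g \psi) = {\textstyle\int} \trace ( \Der \psi \, B J_g ) + \psi
	\bullet E_g + O \big( |\psi| (1+|\Der^2 g|)(|w|+\tau) \big) \ud V.
\end{equation}
Differentiating $\beta J = 0$ with respect to~$p$ gives $\beta \Der_p J = -A$.
Therefore,
\begin{equation} \label{eq:E}
	E_g(x) = - (L_{z,p} g)(x) + c(z,p) \quad \text{with $z = (x,g(x))$ and $p
	= \Der g(x)$}.
\end{equation}
Here, the function $c$ is of class~$\infty$ if $F$ and $H$ are, and $c = 0$ if
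$F$ does not depend on~$z$ and $H = 0$.

Finally, we take $\psi = \zeta^2 w$ in~\eqref{eq:main}, where $\zeta$ is a
cut-off function equal to $1$ on $Z(3r/4)$ with $|\Der \zeta| \lesssim 1/r$. By
\ref{lemma:algebra}\,(\ref{item:kernel})\,(\ref{item:coercive}), the trace term
is bounded from below by a positive multiple of $\zeta^2\tau^2$ plus $O(\zeta
|w| \tau/r)$. Absorbing the terms containing~$\tau$, we obtain
\begin{equation} \label{eq:caccioppoli}
	{\textstyle\int_{Z(3r/4)}} \tau^2 \ud V \lesssim {\textstyle\int_{Z(r)}}
	r^{-2} |w|^2 + r^2 |E_g|^2 \ud \|V\| + {\textstyle\int_{Z(r)}} |w| \ud
	\|\sigma\|.
\end{equation}
\end{miniremark}

\begin{remark}
For affine $g$, inequalities of type~\eqref{eq:caccioppoli} occur in
\cite{All86}, \cite{DT22}, and~\cite{DFT26}.
\end{remark}

\begin{miniremark} \label{miniremark:norms}
We denote by $\PP_l$ the space of polynomial functions $\R^m \to \R^k$ of degree
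at most~$l$. Suppose $0$ is generic with tangent plane~$T(0)$. Then, $\exc(0,r)
\to 0$ as $r \to 0+$. For small~$r$, the quantity $( r^{-m-2} \int_{Z(r)} |P|^2
\ud \|V\| )^{1/2}$ is comparable to $\|P\|_r$, uniformly for $P \in \PP_l$; in
fact, after dilation, these quadratic forms on a finite dimensional space
converge to a positive definite one. Thus, for $P \in \PP_l$ and small~$r$,
\begin{equation} \label{eq:norms}
	\|P\|_r \lesssim \exc(P,r) + \exc(0,r), \qquad | \exc(g+P,r) - \exc(g,r) |
	\lesssim \|P\|_r.
\end{equation}
Moreover, $\|P\|_r \lesssim (r/s)^{l-1} \|P\|_s$ for $s \leq r$ and $l \geq 1$.
\end{miniremark}

\begin{theorem} \label{thm:decay}
Suppose $0$ is generic with tangent plane $T(0)$ and $l$ is a positive integer.

Then, there exists $\Gamma < \infty$ such that, for $0 < \lambda \leq 1/2$ and $0
< \Delta < \infty$, some $\delta > 0$ has the following property. If $0 < r \leq
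\delta$, $0 < \kappa \leq \delta$, and $g : \B(0,r) \to \R^k$ is of class~$2$
with
\begin{equation*}
	\|g\|_r \leq \delta, \quad \exc(g,r) \leq \kappa, \quad r \sup |E_g| \leq
	\delta \kappa, \quad r^{1-m} \|\sigma\| \, Z(r) \leq \Delta \kappa^2,
\end{equation*}
then there exists $Q \in \PP_l$ satisfying
\begin{equation*}
	LQ = 0, \qquad \|Q\|_r \leq \Gamma \kappa, \qquad \exc(g+Q,\lambda r) \leq
	\Gamma \lambda^l \kappa.
\end{equation*}
\end{theorem}

\begin{proof}
Square summable distributional solutions $u$ of $Lu = 0$ in $\U(0,2/3)$ are
smooth and obey interior estimates. We may thus fix $\Gamma$ such that their
Taylor polynomials $Q \in \PP_l$ at~$0$ satisfy $LQ = 0$ and, for $0 < \lambda \leq
1/2$,
\begin{equation} \label{eq:interior}
	\|Q\|_1^2 + 4 \lambda^{-m-2l-2} {\textstyle\int_{\B(0,\lambda)}} |u-Q|^2
	\ud \LL^m \leq \Gamma^2 {\textstyle\int_{\U(0,2/3)}} |u|^2 \ud \LL^m.
\end{equation}

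Suppose that, for some $\lambda$ and $\Delta$, the property fails for each
$\delta = 1/j$, with counterexamples $r_j$, $\kappa_j$, $g_j$. We dilate by
$1/r_j$. This replaces $V$ by a varifold~$V_j$, the functions $B$ and $H$ by
$B(r_j z,S)$ and $r_j H(r_j z,S)$, the function $g_j$ by $g_j(r_j x)/r_j$, and
$\sigma$ by $X \mapsto r_j^{1-m} \sigma(X(\cdot/r_j))$. The inequality
in~\ref{lemma:sobolev} is unaffected. We suppress the index on the dilated
objects other than~$V_j$; in this proof, $O$ and $o$ refer to $j \to \infty$ and
constants may depend on~$\Delta$. We have $\kappa \to 0$, $\|g\|_1 \to 0$,
\begin{equation*}
	{\textstyle\int_{Z(1)}} |w|^2 \ud \|V_j\| \leq \kappa^2, \qquad \sup |E_g|
	= o(\kappa), \qquad \|\sigma\| \, Z(1) \leq \Delta \kappa^2.
\end{equation*}
The factor $1+|\Der^2 g|$ in~\eqref{eq:main} becomes $r_j + |\Der^2 g| = o(1)$, and
\eqref{eq:caccioppoli} yields
\begin{equation} \label{eq:tilt}
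	{\textstyle\int_{Z(3/4)}} \tau^2 \ud V_j \lesssim \kappa^2.
\end{equation}
Let $\theta = \Theta(0)$ and $F_0 = F(0,T(0))$. Since $0$ is generic, there are
functions $f_j : \B(0,1) \to \R^k$ tending to $0$ together with their
derivatives, and functions $\theta_j$ tending to $\theta$ in $\mathbf
L_1(\B(0,1))$, such that $\|V_j\| \restrict Z(1)$ is the sum of a measure of mass
$o(1)$ and of a measure on the graph of $f_j$ which projects onto $\theta_j
\LL^m$. In particular,
\begin{equation} \label{eq:flat}
	{\textstyle\int_{Z(1)}} | Bv - F_0 v |^2 \ud V_j = o(1) \quad \text{for $v
	\in T(0)$}.
\end{equation}
The functions $u_j = (f_j - g)/\kappa$ satisfy $\int \theta_j |u_j|^2 \ud \LL^m
\leq 1$.

Firstly, we prove that \emph{a subsequence of $u_j$ converges in measure on
$\B(0,2/3)$}. Suppose $\zeta \in \DD(\R^m,\R)$ is supported in $\U(0,3/4)$ and
equals $1$ on $\B(0,2/3)$, and $\eta \in \DD(\R^k,\R)$. For large~$j$, the function
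$\zeta(x) \eta(w/\kappa)$ on $Z(1)$ is supported in the interior of $Z(3/4)$. We
define
\begin{equation*}
	\rho_j = \pi_\# \big( \zeta \, \eta(w/\kappa) \, \|V_j\| \restrict Z(1)
	\big).
\end{equation*}
The total variation of $\rho_j - \theta \zeta \eta(u_j) \LL^m$ tends to~$0$. For
$\phi \in \DD(\R^m,\R)$ and $v \in T(0)$, the field $X = \phi \zeta \eta(w/\kappa)
v$ satisfies
\begin{equation*}
	\trace ( \Der X \, B ) = \zeta \eta \Der \phi ( \pi Bv ) + \phi \big( \eta
	\Der \zeta ( \pi Bv ) + \kappa^{-1} \zeta \Der \eta ( N(\Der g) Bv )
	\big).
\end{equation*}
The coefficient of $\phi$ is bounded in $\mathbf L_1(V_j)$ by \eqref{eq:q}
and~\eqref{eq:tilt}, and $H$ and $\sigma$ contribute bounded measures. By
\eqref{eq:flat}, the first summand integrates to $F_0 \rho_j(\Der_v \phi)$, up to
the action on $\Der \phi$ of a measure of total variation $o(1)$. Hence,
\ref{lemma:compactness} applies and a subsequence of $\zeta \eta(u_j)$ converges
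in measure. We let $\eta$ run through functions agreeing with the coordinate
functions on larger and larger balls and take a diagonal subsequence. As
$\limsup_j \LL^m \{ |u_j| > t \} \leq 2t^{-2}$, the assertion follows. We pass to
that subsequence; its limit $u$ satisfies $\theta \int_{\B(0,2/3)} |u|^2 \ud
\LL^m \leq 1$ by Fatou's lemma.

Secondly, we prove that \emph{$|w/\kappa|^2$ does not concentrate in $Z(2/3)$}.
We choose $\Phi : \R \to \R$ of class~$1$ with $0 \leq \Phi' \leq 1$, $\Phi(s) = 0$
for $s \leq 0$, and $\Phi(s) \geq s-1$, and a nonnegative cut-off function
$\zeta$ supported in $Z(3/4)$ and equal to $1$ on $Z(2/3)$. For $t \geq 1$, we
apply \ref{lemma:sobolev} to
\begin{equation*}
	\psi = \zeta \, \kappa^2 \Phi ( |w/\kappa|^2 - t^2 ).
\end{equation*}
We have $\|V_j\| ( \{ \psi > 0 \} ) \leq t^{-2}$, $\psi \lesssim |w|^2 \lesssim 1$,
and $|\Der \psi \, B| \lesssim |w|^2 + |w| \tau$. Therefore, \eqref{eq:tilt}
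implies
\begin{equation*}
	{\textstyle\int_{Z(2/3)}} \big( |w/\kappa|^2 - t^2 - 1 \big)^+ \ud \|V_j\|
	\lesssim t^{-2/m}.
\end{equation*}
Consequently, whenever $0 < s \leq 2/3$ and $\Psi$ is continuous with
$|\Psi(x,y)| \lesssim 1 + |y|^2$,
\begin{equation} \label{eq:limit}
	\lim_{j\to\infty} {\textstyle\int_{Z(s)}} \Psi(x,w/\kappa) \ud \|V_j\| =
	\theta {\textstyle\int_{\B(0,s)}} \Psi(x,u(x)) \ud \LL^m x;
\end{equation}
in fact, this holds for bounded $\Psi$ by the first assertion and extends by the
preceding estimate.

Thirdly, we prove that \emph{$Lu = 0$ in $\U(0,2/3)$}. Let $\chi \in
\DD(\R^k,\R)$ be supported in $\U(0,2/3)$ and equal to $1$ on $\B(0,1/2)$. On the
part of $Z(1)$ where $|y| \geq 1/2$, we have $|w| \geq 1/4$, so its mass is
$O(\kappa^2)$; thus, terms containing $\Der \chi$ are $o(\kappa)$. Suppose $\phi
\in \DD(\U(0,2/3),\R)$, $v \in \R^m = T(0)$, and $w^i$ is a component of~$w$. For
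$X = \chi \phi w^i v$, both $\sigma(X)$ and $\int H \bullet X \ud V_j$ are
$o(\kappa)$. Moreover, $N(\Der g) Bv = F_0 qv + o(1) \tau$ uniformly on $Z(1)$.
Using \eqref{eq:tilt} and~\eqref{eq:flat}, we conclude
\begin{equation*}
	{\textstyle\int} \chi \big( \phi \, (qv)^i + w^i \Der_v \phi \big) \ud V_j
	= o(\kappa).
\end{equation*}
By~\eqref{eq:limit}, the measures $\pi_\# ( \chi \kappa^{-1} q V_j )$ therefore
converge in $\U(0,2/3)$ to the distribution $\theta \Der u$. On the other hand,
for $\phi \in \DD(\U(0,2/3),\R^k)$, we take $\psi = \chi \phi$
in~\eqref{eq:main} and use \ref{lemma:algebra}\,(\ref{item:linear})
and~\eqref{eq:tilt} to obtain
\begin{equation*}
	{\textstyle\int} \chi \trace \big( \Der \phi \, A(0,0)(q) \big) \ud V_j =
	o(\kappa).
\end{equation*}
Dividing by $\kappa$ and passing to the limit yields $Lu = 0$.

Finally, let $Q$ be the Taylor polynomial of~$u$. Since $\theta \geq 1$, we infer
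from \eqref{eq:interior} and~\eqref{eq:limit} that $\|Q\|_1 \leq \Gamma$ and
\begin{equation*}
	\lim_{j\to\infty} \kappa^{-2} \lambda^{-m-2} {\textstyle\int_{Z(\lambda)}}
	|w - \kappa Q|^2 \ud \|V_j\| \leq \Gamma^2 \lambda^{2l}/4.
\end{equation*}
Undoing the dilation, $\kappa Q$ gives a polynomial function with the required
properties for large~$j$, a contradiction.
\end{proof}

\section{Rectifiability of class $\infty$}

\emph{In this section, we additionally suppose that $F$ and $H$ are of
class~$\infty$ and that $\sigma = 0$.} We iterate the decay estimate in
\ref{thm:polynomial} and~\ref{corollary:contact}, and we prove Theorems A and~B
in \ref{thm:smooth} and~\ref{corollary:support}.

\begin{theorem} \label{thm:polynomial}
Suppose $0$ is generic with tangent plane $T(0)$ and $l \geq 2$ is an integer.

Then, there exists $P \in \PP_l$ with $P(0) = 0$, $\Der P(0) = 0$, and
\begin{equation*}
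	\exc(P,r)^2 + r^{-m} {\textstyle\int_{Z(r)}} | S - T(\Der P(x)) |^2 \ud V =
	O(r^{2l-1}).
\end{equation*}
\end{theorem}

\begin{proof}
We term $P \in \PP_l$ \emph{admissible} if and only if $E_P$ is defined near $0$
and $E_P(x) = O(|x|^{l-1})$. Let $P_{[r]}(x) = P(rx)/r$, so that $\|P_{[r]}\|_1 =
\|P\|_r$. By~\eqref{eq:E}, we have $r E_P(rx) = \mathscr E(r,P_{[r]})(x)$, where
\begin{equation*}
	\mathscr E(r,R)(x) = - (L_{z,p} R)(x) + r c(z,p) \quad \text{with $z =
	(rx,rR(x))$, $p = \Der R(x)$}.
\end{equation*}
This is a function of class~$\infty$ of $(r,R,x)$ for $(r,R)$ near $0$ in $\R
\times \PP_l$ and $|x| \leq 1$. Each derivative with respect to $x$ of $\mathscr
E(r,R) + LR$ is $O(|r| + \|R\|_1^2)$, and $LR$ has degree at most $l-2$. Hence, if
$P$ is admissible and $r$ and $\|P\|_r$ are small, Taylor's formula implies
\begin{equation} \label{eq:residual}
	r |E_P(x)| \lesssim ( r + \|P\|_r^2 ) \, (|x|/r)^{l-1} \quad \text{for $|x|
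	\leq r$}.
\end{equation}

The map $L : \PP_l \to \PP_{l-2}$ is onto. Indeed, with respect to the inner
product in which multiplication by $x_i$ is adjoint to $\Der_i$, its adjoint is
multiplication by the transposed symbol of~$L$, which is invertible for $x \neq
0$. We apply the implicit function theorem to the Taylor polynomial of order
$l-2$ of $\mathscr E(r,R)$ at $x=0$, whose derivative with respect to $R$ at
$(0,0)$ equals $-L$. Near $(0,0)$, its zero set thus consists of the pairs $(r, Q
+ \Upsilon(r,Q))$ with $Q \in \PP_l \cap \ker L$, where $\Upsilon$ is of
class~$\infty$ with $\Upsilon(0,0) = 0$ and $\Der_Q \Upsilon(0,0) = 0$. This has two
consequences.
\begin{enumerate}
	\item \label{item:start} For small $r$, there is an admissible $P$ with
	$\|P\|_r \lesssim r$.
	\item \label{item:correct} If $\epsilon > 0$, $P$ is admissible, $Q \in
	\PP_l \cap \ker L$, and $r$, $\|P\|_r$, and $\|Q\|_r$ are sufficiently small
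	in terms of~$\epsilon$, then there is an admissible $P'$ with $\|P' - P -
	Q\|_r \leq \epsilon \|Q\|_r$.
\end{enumerate}

We take $\Gamma$ from~\ref{thm:decay}, fix $0 < \lambda \leq 1/2$ with $2\Gamma
\lambda^{1/2} \leq 1$, and obtain $\delta$ for $\Delta = 1$. By~\eqref{eq:norms}, we
may fix $0 < \epsilon \leq 1$ such that, for small~$r$, adding $R \in \PP_l$ with
$\|R\|_r \leq \epsilon \Gamma \kappa$ to a function changes its excess at scale
$\lambda r$ by at most $\Gamma \lambda^l \kappa$. Let $\eta > 0$ be small and choose
$0 < r_0 \leq \eta^2$ with $\exc(0,r) \leq \eta/2$ for $r \leq r_0$. The constants
below do not depend on $\eta$, $r_0$, or~$i$. With $r_i = \lambda^i r_0$ and
$\kappa_i = \eta \lambda^{i(l-1/2)}$, we will construct admissible $P_i$ such that
\begin{equation*}
	\exc(P_i,r_i) \leq \kappa_i, \qquad \|P_{i+1} - P_i\|_{r_i} \leq 2 \Gamma
	\kappa_i.
\end{equation*}

We obtain $P_0$ from (\ref{item:start}). Suppose $P_0, \ldots, P_i$ have been
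constructed. By~\ref{miniremark:norms}, we have $\|P_i\|_{r_i} \lesssim \eta$ and
\begin{equation*}
	\|P_i\|_{r_0} \lesssim r_0 + {\textstyle\sum_{j<i}} \lambda^{-j(l-1)}
	\kappa_j \lesssim \eta.
\end{equation*}
Thus, \eqref{eq:residual} with $r = r_0$ gives $r_i |E_{P_i}| \lesssim \eta^2
\lambda^{il} \leq \eta \kappa_i$ on $\B(0,r_i)$. If $\eta$ is small enough, then
\ref{thm:decay} applies with $r_i$, $\kappa_i$, and $P_i$, and yields~$Q$; in turn,
(\ref{item:correct}) yields $P_{i+1}$. We have $\|P_{i+1} - P_i\|_{r_i} \leq 2\Gamma
\kappa_i$ and $\exc(P_{i+1},r_{i+1}) \leq 2 \Gamma \lambda^l \kappa_i \leq
\kappa_{i+1}$, as required.

The sequence $P_i$ converges to some $P \in \PP_l$, and
\begin{equation*}
	\|P - P_i\|_{r_i} \lesssim {\textstyle\sum_{j \geq i}}
	\lambda^{-(j-i)(l-1)} \kappa_j \lesssim \kappa_i.
\end{equation*}
Hence, $\exc(P,r) = O(r^{l-1/2})$. By~\eqref{eq:norms}, $\|P\|_r \to 0$, so $P(0) =
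0$ and $\Der P(0) = 0$. Passing to the limit in~\eqref{eq:residual} gives $E_P(x) =
O(|x|^{l-1})$, and \eqref{eq:caccioppoli} yields the remaining estimate.
\end{proof}

\begin{corollary} \label{corollary:contact}
Suppose $b = (a,y_0)$ is generic with tangent plane $T(p)$ and $l$ is a positive
integer.

Then, there exists $g : \R^m \to \R^k$ of class~$\infty$ with $g(a) = y_0$, $\Der
g(a) = p$,
\begin{gather*}
	\sup \{ |y - g(x)| : (x,y) \in \B(b,r) \cap \spt \|V\| \} = O(r^l), \\
	{\textstyle\int_{\B(b,r)}} |S - T(\Der g(x))| \ud V = O(r^{m+l}).
\end{gather*}
\end{corollary}

\begin{proof}
Firstly, suppose $b = 0$ and $p = 0$, and apply \ref{thm:polynomial} with a large
integer $l'$ in place of~$l$. If $r$ is small, $z \in Z(r/2) \cap \spt\|V\|$, and $t
= |y - P(x)| > 0$, then $\B(z,t/4) \subset Z(r)$ and $|w| \geq t/2$ on this ball.
Thus, \ref{corollary:lower} implies $t^{m+2} \lesssim r^{m+2l'+1}$. For large $l'$,
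this estimate and Hölder's inequality give the conclusion with $g = P$.

In general, we apply this case in orthonormal coordinates adapted to $b$ and
$T(p)$. Near~$b$, the resulting submanifold is also the graph of a function $g$ of
class~$\infty$ in the original coordinates. The estimates carry over, as the
vertical projections of a point $z$ onto the submanifold in the two systems both
have distance from $z$ comparable to that of the submanifold.
\end{proof}

\begin{miniremark} \label{miniremark:jacobian}
For $S \in \G$, we let $\gamma(S) = \| \bigwedge_m (\pi|S) \|$. Thus,
$\gamma(T(p))^{-1}$ is the area element of a graph of slope~$p$.
\end{miniremark}

\begin{theorem} \label{thm:smooth}
There exists a countable family of pairs $(M,\vartheta)$ with the properties
stated in Theorem~B.
\end{theorem}

\begin{proof}
We choose finitely many orthonormal coordinate systems such that each plane
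equals $T(p)$ with $|p| \leq 1/2$ in one of them. By \ref{corollary:contact} with
$l=2$, near each generic point, $\spt\|V\|$ lies in a cone of slope~$1$ in such a
system. Hence, $\|V\|$ almost all of $\Omega$ is covered by countably many compact
sets $C$ of generic points, each having the following property in one of the
systems. The tangent planes at the points of $C$ are graphs, and $C$ is contained
in an open ball $W$, with closure in~$\Omega$, such that
\begin{equation} \label{eq:cone}
	|y - y_0| \leq |x - a| \quad \text{whenever $(a,y_0) \in C$ and $(x,y) \in W
	\cap \spt\|V\|$}.
\end{equation}
We fix $C$ and $W$ and let $K = \pi[C]$. By~\eqref{eq:cone}, $\pi|C$ has a
Lipschitzian inverse, so subsets of $C$ with $\LL^m$ null projection are $\|V\|$
null. We consider the distributions
\begin{equation*}
	\rho = \pi_\# ( \|V\| \restrict W ), \qquad Y = \pi_\# ( y \, \|V\| \restrict
	W ).
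\end{equation*}

We will show that \emph{$\rho$ and $Y$ are pointwise differentiable of every
order at each $a \in K$}. Let $b \in C$ lie above~$a$. By~\eqref{eq:cone}, the part
of $W \cap \spt\|V\|$ above $\B(a,r)$ is contained in $\B(b,2r)$. As $b$ is generic,
$\rho$ is therefore pointwise differentiable of order~$0$ at~$a$, with $\pt \Der^0
\rho(a) \geq \Theta(b) \geq 1$. Given $l \geq 2$, let $g_l$ be the function furnished
by~\ref{corollary:contact}. Denote by $\bar B(x)$, $\bar F(x)$, and $\bar H(x)$ the
values of $B$, $F$, and $H$ at $((x,g_l(x)),T(\Der g_l(x)))$. For $v \in \R^m$, we
define functions of class~$\infty$ near~$a$ by
\begin{equation*}
	\xi_v = \bar F^{-1} I(\Der g_l) v, \qquad \alpha_v = \trace ( \Der \xi_v \,
	\pi \bar B ) + \bar H \bullet \xi_v,
\end{equation*}
and we note $\pi \bar B \xi_v = v$. Suppose $r$ is small, $\spt \phi \subset
\B(a,r)$, and $|\Der \phi| \leq 1/r$. We test $\sigma = 0$ with $\phi(x) \xi_v(x)$,
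multiplied by a function supported in $W$ and equal to $1$ near $\B(b,2r)$.
Replacing $B$ and $H$ by $\bar B$ and $\bar H$ causes an error $O(r^{m+l-1})$
by~\ref{corollary:contact}. Thus, $\rho ( \Der_v \phi + \alpha_v \phi ) =
O(r^{m+l-1})$, and we have
\begin{equation} \label{eq:system}
	| \Der_v \rho - \alpha_v \rho |_{1,a,r} = O(r^{l-1}), \qquad | Y - g_l \rho
	|_{0,a,r} = O(r^l),
\end{equation}
the second estimate being immediate from~\ref{corollary:contact}. If $\rho$ is
pointwise differentiable of order $i \leq l-2$ at~$a$, then so is $\alpha_v \rho$,
hence so is $\Der_v \rho$. By
\ref{miniremark:distributions}\,(\ref{item:derivatives}), $\rho$ is then pointwise
differentiable of order $i+1$ at~$a$. As $l$ is arbitrary, the assertion for $\rho$
follows inductively, and \eqref{eq:system} implies the assertion for~$Y$.

Given $\epsilon > 0$, we apply \ref{miniremark:distributions}\,(\ref{item:lusin})
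to $R = (\rho,Y)$ for every positive integer~$l$, with $2^{-l}\epsilon$ in place
of~$\epsilon$. Removing open sets which contain the exceptional sets, we obtain a
compact subset $K'$ of $K$ with $\LL^m(K \without K') < \epsilon$ on which, for
each~$l$, the pointwise differentials of $R$ up to order $l$ are the derivatives of
a function of class~$l$. They thus satisfy Whitney's compatibility conditions of
all orders on~$K'$. By Whitney's extension theorem for class~$\infty$, see
\cite[Theorem I]{Whi34}, there exist $s : \R^m \to \R$ and $t : \R^m \to \R^k$ of
class~$\infty$ whose derivatives on $K'$ are the pointwise differentials of $\rho$
and~$Y$. On the open set where $s>0$, which contains~$K'$, we let $g = t/s$. We
define $M$ to be the graph of~$g$ and put
\begin{equation*}
	\vartheta(x,g(x)) = s(x) \, \gamma ( T(\Der g(x)) ).
\end{equation*}

Suppose $a \in K'$ and $b \in C$ lies above~$a$. By~\eqref{eq:system} and the
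uniqueness of pointwise differentials, the derivatives of $t - g_l s$ of order
less than~$l$ vanish at~$a$. Hence, $g - g_l = O(|x-a|^l)$ and $\Der g - \Der g_l =
O(|x-a|^{l-1})$. As $l$ is arbitrary, $b \in M$ and the estimates
in~\ref{corollary:contact} hold with this function $g$ for all~$l$. This includes
the first estimate of Theorem~B. It also shows that, for every~$l$,
\begin{gather*}
	{\textstyle\int} \psi \big( \tfrac{z-b}r, S \big) \ud V = \rho(\phi_r) +
	O(r^l), \\
	\text{where $\phi_r(x) = \psi \big( r^{-1} ( (x,g(x)) - b ), T(\Der g(x))
	\big)$}.
\end{gather*}
The function $\phi_r$ is supported in a ball of radius $O(r)$ about~$a$ and
satisfies $\Der^i \phi_r = O(r^{-i})$ for each~$i$. Therefore, $\rho(\phi_r) = \int
\phi_r s \ud \LL^m + O(r^l)$ for every~$l$, and the area formula yields the second
estimate of Theorem~B. We let $\epsilon$ run through a null sequence and $C$
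through the countable cover.
\end{proof}

\begin{corollary} \label{corollary:support}
Countably many $m$ dimensional submanifolds of class~$\infty$ cover $\HH^m$ almost
all of $\spt\|V\|$.
\end{corollary}

\begin{proof}
By \ref{corollary:lower} and \cite[2.10.19\,(3)]{Fed69}, $\HH^m \restrict
\spt\|V\|$ is absolutely continuous with respect to~$\|V\|$. The conclusion thus
follows from~\ref{thm:smooth}.
\end{proof}

\section{Perpendicularity}

\emph{In this section, we return to the hypotheses of~\ref{miniremark:setup} and
suppose that $F$ does not depend on~$z$ and $H = 0$}, so that $\sigma = \delta_F V$.
We deduce a decay estimate in~\ref{thm:brakke} and prove Theorem~C
in~\ref{thm:perp}.

\begin{theorem} \label{thm:brakke}
Suppose $b$ is generic with tangent plane~$T$.

Then, there holds
\begin{equation*}
	{\textstyle\int_{\B(b,r)}} r^{-2} \dist(z-b,T)^2 + |S-T|^2 \ud V(z,S) =
	o(r^{m+1}).
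\end{equation*}
\end{theorem}

\begin{proof}
We assume $b = 0$ and $T = T(0)$. By~\eqref{eq:E}, $E_g = 0$ for affine~$g$. We
take $\Gamma$ from \ref{thm:decay} with $l = 1$ and fix $0 < \lambda \leq 1/2$ with
$\Gamma \lambda^{1/4} \leq 1$. Given $\epsilon > 0$, we use \eqref{eq:sigma} to
choose $\Delta$ with $\|\sigma\| \, Z(r) \leq \Delta \epsilon^2 r^m$ for small~$r$.
For small~$r_0$, we let
\begin{equation*}
	r_i = \lambda^i r_0, \qquad \kappa_i = \sup \big\{ \lambda^{3i/4}
	\exc(0,r_0), \ \epsilon r_i^{1/2} \big\}.
\end{equation*}
Starting with $g_0 = 0$, \ref{thm:decay} inductively yields affine functions $g_i$
with $\exc(g_i,r_i) \leq \kappa_i$ and $\|g_{i+1} - g_i\|_{r_i} \leq \Gamma
\kappa_i$; the condition $\|g_i\|_{r_i} \leq \delta$ is ensured
by~\eqref{eq:norms}. Since $\kappa_{i+1} \leq \lambda^{1/2} \kappa_i$, they converge
to an affine function $g$ with $\exc(g,r_i) \lesssim \kappa_i$, where the constant
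does not depend on~$\epsilon$. By~\eqref{eq:norms}, $g = 0$. As $\kappa_i = \epsilon
r_i^{1/2}$ for large $i$ and $\epsilon$ is arbitrary, $\exc(0,r) = o(r^{1/2})$. The
tilt is then estimated by \eqref{eq:caccioppoli} and~\eqref{eq:sigma}.
\end{proof}

\begin{remark}
For integral varifolds and the area integrand, this is due to
Brakke~\cite[5.7]{Bra78}.
\end{remark}

\begin{theorem} \label{thm:perp}
The conclusions of Theorem~C hold.
\end{theorem}

\begin{proof}
By \ref{miniremark:generic}, \ref{thm:brakke}, and Egorov's theorem, it is
sufficient to consider the points $\hat a = (a,f(a))$ with $a \in K$ in the
following situation. The set $K \subset \R^m$ is compact, $f : \R^m \to \R^k$ is of
class~$1$ with $|\Der f| \leq 1/16$, and each $\hat a$ is generic with respect to
the graph of~$f$. Moreover, with $w_a(z) = y - f(a) - \Der f(a)(x-a)$, there are
$r_0 > 0$ and a nondecreasing function $\omega$ with $\omega(0+) = 0$ such that
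$\B(\hat a,r_0) \subset \Omega$ and
\begin{equation*}
	{\textstyle\int_{\B(\hat a,s)}} |w_a|^2 \ud \|V\| \leq \omega(s) s^{m+3}
	\quad \text{for $a \in K$ and $0 < s \leq r_0$}.
\end{equation*}
With $\gamma$ as in~\ref{miniremark:jacobian}, we define a compact subset of
$\Omega$ and a distribution in $\R^m$ by
\begin{gather*}
	W = \{ (x,y) : |y - f(x)| \leq \dist(x,K) \leq r_0/3 \}, \\
	R(\phi) = {\textstyle\int_W} \phi(x) \gamma(S) \ud V(z,S).
\end{gather*}
We fix $a \in K$ and suppose $r$ is small. The part of $W$ above $\B(a,r)$ lies in
$\B(\hat a,3r)$ and contains the graph of $f|\B(a,r)$. As $\hat a$ is generic, it
follows that $\pt \Der^0 R(a) = \Theta(\hat a)$.

Firstly, we verify
\begin{equation} \label{eq:outside}
	\|V\| ( \B(\hat a,4r) \without W ) = o(r^{m+1}).
\end{equation}
For $z$ in this set, $t = |y - f(x)|$ satisfies $\dist(x,K) < t \leq 5r$. Suppose
$s/2 < t \leq s$, where $s = 2^{-i} 5r$, and let $K_s$ be a maximal $s$ separated
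subset of $K \cap \B(a,8r)$; it has $O((r/s)^m)$ elements. Some $c \in K_s$
satisfies $|x-c| \leq 2s$, whence $|w_c(z)| \geq s/4$ and $|z - \hat c| \leq 4s$. The
points $z$ corresponding to $s$ thus have mass at most a constant times $(r/s)^m
\omega(20r) s^{m+1}$. Summing over $i$ yields~\eqref{eq:outside}.

Let $\chi$ be a cut-off function supported in $\B(\hat a,4r)$ and equal to $1$ near
$\B(\hat a,3r)$, with $|\Der \chi| \lesssim 1/r$. If $X$ is of class~$1$, vanishes
for $|x-a| \geq r$, and satisfies $|X| + r|\Der X| \lesssim 1$ on $\B(\hat a,4r)$,
then \eqref{eq:outside} implies
\begin{equation} \label{eq:local}
	\sigma(\chi X) = {\textstyle\int_W} \trace ( \Der X \, B ) \ud V + o(r^m).
\end{equation}
We let $p = \Der f(a)$ and $T = T(p)$, and take $\tau$ and $q$ as
in~\ref{miniremark:graphs}. By~\ref{thm:brakke},
\begin{equation} \label{eq:errors}
	{\textstyle\int_{\B(\hat a,4r)}} r^{-1} \tau^2 + r^{-2} |w_a| \tau \ud V =
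	o(r^m).
\end{equation}

Secondly, suppose $\xi \in \DD(\R^m,\R^m)$ is supported in $\B(a,r)$, $\Div \xi =
0$, and $|\Der \xi| \lesssim r^{-2}$. For a component $w_a^i$ of~$w_a$, the field $X
= w_a^i I(p) \xi$ satisfies
\begin{equation*}
	\trace ( \Der X \, B ) = F(T) (q\xi)^i + w_a^i \big( F(T) \Div \xi +
	O(r^{-2}\tau) \big),
\end{equation*}
and $\sigma(\chi X) = o(r^m)$ by~\eqref{eq:sigma}. Hence, \eqref{eq:local}
and~\eqref{eq:errors} yield
\begin{equation} \label{eq:null}
	{\textstyle\int_W} q \xi \ud V = o(r^m).
\end{equation}

Thirdly, suppose $v \in \R^m$, $\phi_0 \in \DD(\R^m,\R)$ is supported in $\B(0,1)$,
$\phi(x) = \phi_0((x-a)/r)$, and $X = \phi I(p) v$. Let $G(p') =
F(T(p'))/\gamma(T(p'))$, and write $\upsilon \otimes \Der\phi$ for the linear map
$x' \mapsto \Der \phi(x)(x') \upsilon$. The map $1 + t \Der X$ changes the slope of $S
= T(p')$ to $p' - t (p'-p)v \otimes \Der \phi + O(t^2)$, and it multiplies projected
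area on $S$ by $1 + t \Der_v \phi$. By the definition of~$B$, we thus have
\begin{equation*}
	\trace ( \Der X \, B(S) ) = \gamma(S) \big( G(p') \Der_v \phi - \Der G(p')
	\big( (p'-p) v \otimes \Der \phi \big) \big).
\end{equation*}
Expanding at $p' = p$ and using~\eqref{eq:q}, we obtain, for all $S \in \G$,
\begin{equation*}
	\trace ( \Der X \, B(S) ) = G(p) \gamma(S) \Der_v \phi + \gamma(T) \Der G(p)
	\big( q \Der_v \phi - qv \otimes \Der \phi \big) + O(r^{-1}\tau^2).
\end{equation*}
The argument of $\Der G(p)$ maps the $i$-th standard base vector $e_i$ onto $q
\xi_i$, where $\xi_i = (\Der_v \phi) e_i - (\Der_i \phi) v$ has divergence zero.
Consequently, \eqref{eq:local}, \eqref{eq:errors}, and \eqref{eq:null} imply
\begin{equation*}
	\sigma(\chi X) = G(p) R(\Der_v \phi) + o(r^m).
\end{equation*}
On the other hand, as $\hat a$ is generic,
\begin{equation*}
	\lim_{r \to 0+} r^{-m} \sigma(\chi X) = - \gamma(T)^{-1} \Theta(\hat a) \big(
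	\mathbf h(\hat a) \bullet I(p) v \big) {\textstyle\int} \phi_0 \ud \LL^m.
\end{equation*}
Thus, $\Der_v R$ is pointwise differentiable of order~$0$ at~$a$. By
\ref{miniremark:distributions}\,(\ref{item:derivatives}), $R$ is pointwise
differentiable of order~$1$ at~$a$, with
\begin{equation*}
	\pt \Der^0 R(a) = \Theta(\hat a), \qquad \pt \Der^1 R(a)(v) = F(T)^{-1}
	\Theta(\hat a) \, \mathbf h(\hat a) \bullet I(p) v.
\end{equation*}

By \ref{miniremark:distributions}\,(\ref{item:lusin}), outside a subset of $K$ of
arbitrarily small measure, these are the value and the derivative at $a$ of a
function $\vartheta$ of class~$1$. At the density points of the remaining set,
$\Theta$ is approximately differentiable at $\hat a$, with the same approximate
differential as $\vartheta \circ \pi$. This proves the formula. If $V$ is integral,
then $\Theta$ is integer valued $\|V\|$ almost everywhere, so its approximate
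differential vanishes $\|V\|$ almost everywhere.
\end{proof}

\end{document}
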